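\documentclass[11pt,a4paper,reqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\en}{\mathsf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

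\title{Uniqueness of conical tangent flows\\ for harmonic and Yang--Mills flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the uniqueness of blow-ups at finite-time singularities of the harmonic map flow into a real-analytic manifold, the harmonic flow of geometric structures, and the Yang--Mills flow. In every dimension, we prove that if one tangent flow is a smooth conical shrinker, then the whole rescaled flow converges to it. The singularity is then isolated, and the map or connection at the singular time has a unique tangent cone. No symmetry, stability or integrability is assumed. As a consequence, every Type-I singularity has a unique tangent flow in the first dimension where such singularities occur: three for maps and five for connections.
\end{abstract}

\tableofcontents

\section{Introduction}

A monotonicity formula produces self-similar models for a singularity, but only along subsequences of scales. For the harmonic map flow this goes back to Struwe \cite{Str88} and Grayson--Hamilton \cite{GH96}, and for the Yang--Mills flow to Weinkove \cite{Wei04}. Whether the model depends on the subsequence is the \emph{uniqueness problem for tangent flows}. Its elliptic counterpart, for cones with smooth link, was solved by Simon \cite{Sim83} for maps into analytic targets and by Yang \cite{Yan03} for connections. We prove the parabolic version for conical shrinkers.

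Our starting point is the work of Dwivedi--Loubeau--S\'a Earp \cite{DLS21} on $\mathrm{Spin}(7)$-structures. They regard a geometric structure as a section of a bundle and control its flow by the torsion, weighted by a backward heat kernel. This quantity is almost monotone, and its smallness implies regularity. They deduce that Type-I blow-ups subconverge to shrinking solitons, and do not address uniqueness. We use the same two tools to keep the flow conical at all intermediate scales, and then determine a rate at which the weighted energy converges.

Let $(M^n,g)$ be a closed Riemannian manifold, and $P\to M$ a principal bundle with compact group $G$. We treat two flows at once, each with a tensor $T$ of scaling weight $m$.
\begin{itemize}
\item[(H)] $G$ acts isometrically on a closed \emph{real-analytic} Riemannian manifold $N$, and $P$ has a fixed connection. A section $\sigma$ of $P\times_GN$, with torsion $T=d^{\mathcal V}\sigma$, evolves by $\partial_t\sigma=\Div T$. Here $m=1$.
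\item[(YM)] A connection $A$ on $P$, with curvature $T=F_A$, evolves by $\partial_tA=\Div T=-d_A^*F_A$. Here $m=2$.
\end{itemize}
For trivial $G$, case (H) is the harmonic map flow. For $N=\mathrm{SO}(n)/H$ and $P$ the frame bundle, it is the harmonic flow of $H$-structures \cite{LS23,DLS21,FLMS22}, and analyticity is automatic. The metric $g$ need only be smooth. Solutions are smooth on $M\times[-t_0,0)$, so that the singular time is $0$. We also allow $M=\bR^n$ with flat background data, provided $T$ is bounded on compact time intervals.

Fix $x_0\in M$ and normal coordinates there. In case (H), a local trivialisation turns $\sigma$ into an $N$-valued map $u(x,t)$. In case (YM), fix a point of $P_{x_0}$ and transport it along radial geodesics using $A(t)$. This turns $A(t)$ into a $\mathfrak g$-valued $1$-form $u(x,t)$ in \emph{radial gauge}, meaning $x\hook u=0$. In both cases put
\begin{equation}\label{eq:rescale}
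p=m-1,\qquad \lambda=e^{-s/2},\qquad w(y,s)=\lambda^p\,u(\lambda y,-\lambda^2).
\end{equation}

\begin{definition}
A \emph{shrinker} is a smooth map $U:\bR^n\to N$, or a smooth connection $U$ on $\bR^n$ in radial gauge, such that $\Div T_U=\frac12\,y\hook T_U$. It is \emph{conical} if $|T_U(y)|\to0$ as $|y|\to\infty$. It is a \emph{tangent flow} at $x_0$ if, for some $s_j\to\infty$, we have $w(\cdot,s_j+s)\to U$ in $C^\infty_{\rm loc}(\bR^n)$, locally uniformly in $s\in\bR$.
\end{definition}

Nontrivial conical shrinkers exist for both flows \cite{Fan99,Gas02,Wei04}.

\begin{thmx}[uniqueness of conical tangent flows]\label{thm:A}
Suppose that one tangent flow of \textup{(H)} or \textup{(YM)} at $x_0$ is a conical shrinker $U$. Then:
\begin{enumerate}[(i)]
\item There is $\nu>0$ such that $\|w(\cdot,s)-U\|_{C^k(B_R)}=O(s^{-\nu})$ as $s\to\infty$, for all $k$ and $R$. In particular, every sequence of blow-ups at $x_0$ converges to $U$.
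\item Near $(x_0,0)$ we have $|\nabla^kT|(x,t)\le C_k\big(d(x,x_0)+\sqrt{-t}\,\big)^{-m-k}$ for all $k\ge0$.
\item The flow extends smoothly to $t=0$ on a punctured neighbourhood of $x_0$. The dilations about $x_0$ of the terminal section, or of the terminal connection in suitable gauges, converge locally uniformly on $\bR^n\setminus\{0\}$ to the cone $U_\infty(x)=\lim_{r\to\infty}r^pU(rx)$.
\end{enumerate}
\end{thmx}

Theorem \ref{thm:A} assumes no bound on the blow-up rate. The flow is of \emph{Type I} at $x_0$ if $|T|\le C(-t)^{-m/2}$ near $x_0$. Type-I singularities first occur in dimension $2m+1$, and in that dimension we settle their uniqueness completely.

\begin{thmx}[Type-I singularities]\label{thm:B}
Let $n=3$ in case \textup{(H)}, or $n=5$ in case \textup{(YM)}. If the flow is of Type I at $x_0$, then it has exactly one tangent flow there, which is a conical shrinker, and all conclusions of Theorem \ref{thm:A} hold. In particular, a Type-I flow on a closed manifold of this dimension has finitely many singular points.
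\end{thmx}

To our knowledge, convergence of the full rescaled flow to a nontrivial shrinker was previously known, for these equations, only under symmetry or near particular stable shrinkers; see \cite{BDS17,DS19} and, most recently, \cite{AKS26,Wit26}. In dimension two singularities are bubbles, and Rupflin--Waldron--Woodward \cite{RWW26} have proved a weighted {\L}ojasiewicz inequality near an isolated bubble. The examples of White \cite{Whi92} and Topping \cite{Top04} show that the related elliptic and two-dimensional statements fail for targets that are merely smooth.

More is known for other flows. For mean curvature flow, uniqueness holds for compact \cite{Sch14}, cylindrical \cite{CM15} and asymptotically conical \cite{CS21} shrinkers, and it has been announced at the first singular time of any closed embedded surface in $\bR^3$ \cite{OAI26}. For conical Ricci shrinkers, see \cite{LYZ26}. The closest precedent is the theorem of Chodosh--Schulze \cite{CS21}. We borrow its plan, which is to prove a {\L}ojasiewicz--Simon inequality for entire conical perturbations and then localise it. The cut-off radius is a version of the shrinker scale of \cite{CM15}.

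In \S\ref{sec:mono} we derive monotonicity and $\varepsilon$-regularity for both flows together. The main work is in \S\ref{sec:loj}. The Gaussian energy is not an analytic function on the Gaussian Sobolev space, so we perform Simon's reduction in a space of fields with conical decay, using Mehler's formula. For connections, the drift term in the shrinker equation is nonlinear and has an unbounded coefficient. A suitable gauge-fixing term makes it linear, and we construct the corresponding Coulomb gauge on all of $\bR^n$. Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:sing}. We make no claim about singular tangent flows, or about the non-conical shrinkers which can model Type-I singularities when $n>2m+1$.

\bigskip
\noindent\textbf{Notation and Conventions.}
We write $\jy=(1+|y|^2)^{1/2}$ and $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$. An unlabelled norm $\|\cdot\|$ is that of $L^2(\gamma)$. Ordinary derivatives are denoted by $\partial$, the Laplacian is $\Delta=\nabla_i\nabla_i$, and $*$ stands for a bilinear expression with constant coefficients. Positive constants $c,C$ may depend on the background data and on the given solution.

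\section{Monotonicity and $\varepsilon$-regularity}\label{sec:mono}

The estimates in this section adapt those of \cite{Str88,Ham93,DLS21}. We include proofs because we need them in a form common to both flows.

\subsection{The common setting}

In an orthonormal frame, write $T_i=e_i\hook T$ and
\[
v=\Div T,\qquad j_i=\langle v,T_i\rangle,\qquad S_{ik}=\langle T_i,T_k\rangle,\qquad \en=\tfrac12|T|^2=\tfrac1{2m}\tr S.
\]
Both flows satisfy
\begin{gather}
\partial_t\en=\Div j-|v|^2,\qquad \Div S=j+\nabla\en+O(|T|),\label{eq:cons}\\
(\partial_t-\Delta)\en\le C(1+\en^{1+1/m}).\label{eq:bochner}
\end{gather}
The first identity follows from $\nabla_tT=\nabla v$, respectively $\partial_tF_A=d_Av$. It shows that the total energy on a closed manifold does not increase. The second follows from the Bianchi identity. Its error term occurs only in case (H), where $\nabla_iT_k-\nabla_kT_i$ is the vertical vector generated by the curvature of $P$. Finally, \eqref{eq:bochner} is the Bochner inequality, cf.\ \cite[\S2.2]{DLS21} and \cite{Wei04}.

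We also use the local Shi-type estimates: for small $\rho$,
\begin{equation}\label{eq:shi}
|T|\le C_0\rho^{-m}\ \text{ on }B_\rho(x)\times[t-\rho^2,t]
\quad\Longrightarrow\quad |\nabla^kT|(x,t)\le C_k\rho^{-m-k},
\end{equation}
where $C_k$ depends on $C_0$ and the background. In case (H) this is interior regularity for a semilinear parabolic system. For case (YM), see \cite{Wei04}.

\subsection{Almost monotonicity}

Fix a small $\rho_0>0$. For $x\in M$, let $\psi$ be a smooth function comparable to $d(x,\cdot)^2$ and equal to it on $B_{\rho_0}(x)$. We can arrange that, uniformly in $x$,
\[
\nabla^2\psi=2g+O(\psi),\qquad |\nabla\psi|^2=4\psi+O(\psi^2).
\]
On $\bR^n$ we take $\psi=d(x,\cdot)^2$. Given $t_1\in\bR$ and $\tau=t_1-t\in(0,1]$, define
\[
\cK=(4\pi\tau)^{-n/2}e^{-\psi/4\tau},\qquad
\Theta=\tau^m\int_M\en\,\cK,\qquad
\cD=\tau^{m+1}\int_M|v+\nabla\log\cK\hook T|^2\,\cK.
\]

\begin{lemma}\label{lem:mono}
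We have $\displaystyle \frac{d\Theta}{dt}\le-\frac{\cD}{\tau}+C\tau^{-1/2}\Theta+C$.
\end{lemma}

\begin{proof}
By \eqref{eq:cons},
\begin{align*}
\frac d{dt}\int\en\cK&=\int\en\,\partial_t\cK-|v|^2\cK-\langle j,\nabla\cK\rangle,\\
\int\langle j,\nabla\cK\rangle&=\int\en\,\Delta\cK-\langle S,\nabla^2\cK\rangle+O(|T||\nabla\cK|).
\end{align*}
Write $-j=-2j+j$ in the first line, substitute the second line and complete the square:
\[
\frac d{dt}\int\en\cK=\int\en(\partial_t+\Delta)\cK-|v+\nabla\log\cK\hook T|^2\cK-\langle S,\nabla^2\log\cK\rangle\cK+O(|T||\nabla\cK|).
\]
Here $-\nabla^2\log\cK=g/2\tau+O(\psi/\tau)$. The leading term contributes $(m/\tau)\int\en\cK$, which cancels the derivative of $\tau^m$. Moreover,
\[
|(\partial_t+\Delta)\cK|\le C\Big(\frac\psi\tau+\frac{\psi^2}{\tau^2}\Big)\cK,\qquad
|T||\nabla\cK|\le C\Big(\en\,\frac\psi\tau+\frac1\tau\Big)\cK .
\]
The total error in $d\Theta/dt$ is thus at most $C\tau^m\int\en(\psi/\tau+\psi^2/\tau^2)\cK+C$. The region $\{\psi\le\tau^{3/4}\}$ contributes at most $C\tau^{-1/2}\Theta$. On its complement the coefficient of $\en$ is bounded, and we use the bound on the total energy. On $\bR^n$ there are no errors.
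\end{proof}

Take $0<r\le\rho\le\rho_0$ and $t\in[-\rho_0^2,0)$, and integrate Lemma \ref{lem:mono} over $[t-\rho^2,t]$ with $t_1=t+r^2$. This gives
\begin{equation}\label{eq:balls}
r^{2m-n}\int_{B_r(x)}\en(\cdot,t)\le C\rho^{2m-n}\int_M\en(\cdot,t-\rho^2)\,e^{-c\,d(x,\cdot)^2/\rho^2}+C\rho^2 .
\end{equation}
The choice $\rho=\rho_0$ shows that the left side is uniformly bounded. Covering by balls of radius $\rho$, we obtain a tail estimate, for any fixed $c>0$ and all $L\ge1$:
\begin{equation}\label{eq:tail}
\rho^{2m-n}\int_{M\setminus B_{L\rho}(x)}\en(\cdot,t)\,e^{-c\,d(x,\cdot)^2/\rho^2}\le C/L .
\end{equation}

\subsection{$\varepsilon$-regularity}

\begin{proposition}\label{prop:eps}
There are $\varepsilon,K,\rho_1>0$ with the following property. If $\rho\le\rho_1$ and $\rho^{2m}\en\le\varepsilon$ on $B_{K\rho}(x)\times\{-\rho^2\}$, then $\rho^{2m}\en\le C$ on $B_\rho(x)\times[-\rho^2/2,0)$.
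\end{proposition}

\begin{proof}
Rescale so that $\rho=1$. By \eqref{eq:balls} and \eqref{eq:tail},
\[
r^{2m-n}\int_{B_r(x')}\en(\cdot,t)\le\kappa:=C(\varepsilon+K^{-1}+\rho_1^2)
\]
whenever $x'\in B_2(x)$, $t\in[-\frac34,0)$ and $r\le\frac12$. Put
\[
q=\en^{1/2m},\qquad \omega(x',t)=\min\Big\{2-d(x,x'),\sqrt{t+\tfrac34}\Big\}.
\]
For $\bar t<0$, let $(x',t')$ maximise $\omega q$ on $\overline{B_2(x)}\times[-\frac34,\bar t\,]$. Suppose the maximum exceeds $1/r_1$, where $r_1\le\frac12$, and set $r=1/q(x',t')\le r_1\omega(x',t')\le r_1$.

On $B_r(x')\times[t'-r^2,t']$ we have $\omega\ge\frac12\omega(x',t')$, and hence $q\le2/r$. So \eqref{eq:bochner} gives $(\partial_t-\Delta)(\en+r^2)\le Cr^{-2}(\en+r^2)$ there. The parabolic mean value inequality yields $r^{-2m}\le C\kappa r^{-2m}+Cr^2$, which is false if $\kappa$ and $r_1$ are small. Thus $\omega q\le1/r_1$, independently of $\bar t$.
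\end{proof}

\subsection{Parabolic rescaling}

In case (H), embed $N$ analytically and isometrically in some $\bR^d$ \cite{Nas66}. As in \cite{Ham75}, average the Euclidean metric on a tubular neighbourhood with its pull-back under the normal reflection. The resulting metric $h$ is analytic, and $N$ is totally geodesic for $h$. The tension field of an $N$-valued map is therefore the same in $N$ and in the tube.

A \emph{field} $w$ on a domain in $\bR^n$ is a map into the tube, or a $\mathfrak g$-valued $1$-form. For maps, put $T_w=\partial w$ and $\Div T_w=\Delta w+\Gamma(w)(\partial w,\partial w)$, where $\Gamma$ denotes the Christoffel symbols of $h$, and let $\nabla=\partial$. For $1$-forms, put $T_w=F_w$ and let $\nabla$ be the covariant derivative of $w$. With the Euclidean metric on the domain, and with $h$ on the target in case (H), define
\[
\cF(w)=\int_{\bR^n}\en_w\,d\gamma,\qquad \cM(w)=-\Div T_w+\tfrac12\,y\hook T_w .
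\]
Then $\cM$ is the $L^2(\gamma)$-gradient of $\cF$. For maps, and for connections in radial gauge,
\begin{equation}\label{eq:radial}
(y\cdot\partial+p)\,w=y\hook T_w .
\end{equation}
In case (YM) this gives $w(y)=\int_0^1ty\hook F_w(ty)\,dt$. By induction, bounds on all $\nabla^kF_w$ over a ball $B_R$ imply bounds on all $\partial^kw$ there.

From now on $\Theta$ and $\cD$ are centred at $(x_0,0)$ and regarded as functions of $s$. Since $\Theta$ is bounded, Lemma \ref{lem:mono} becomes
\begin{equation}\label{eq:monos}
\Theta'(s)\le-\cD(s)+C\lambda .
\end{equation}
In particular $\Theta(s)$ has a limit, and $\int^\infty\cD\,ds<\infty$. By \eqref{eq:tail}, the limit equals $\cF(U)$ for any tangent flow $U$.

\begin{lemma}\label{lem:compare}
Let $L\ge1$ and $\lambda L\le\rho_0$. Suppose that $\lambda^{m+k}|\nabla^kT|\le C_k$ on $B_{\lambda L}(x_0)\times\{-\lambda^2\}$ for all $k$. Then $w=w(\cdot,s)$ satisfies
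\begin{equation}\label{eq:compare}
\Big|\Theta-\int_{B_L}\en_w\,d\gamma\Big|\le C(\lambda+L^{-1}),\qquad
\int_{B_L}|\cM(w)|^2d\gamma\le C(\cD+\lambda^2).
\end{equation}
For every $k$, every $\beta\in(0,1)$ and every $R\le L-1$,
\begin{equation}\label{eq:speed}
\|\partial_sw\|_{C^k(B_R)}\le C_{k,R,\beta}\,(\cD+\lambda^2)^{\beta/2}.
\end{equation}
The constants are independent of $s$ and $L$.
\end{lemma}

\begin{proof}
The rescaled metric differs from the Euclidean one by $O(\lambda^2|y|^2)$. In case (H), the rescaled background connection is $O(\lambda)$. Hence $\lambda^{2m}\en=\en_w+O(\lambda\jy)$ on $B_L$, and
\[
V:=\lambda^{m+1}\big(v+\nabla\log\cK\hook T\big)=-\cM(w)+O(\lambda\jy).
\]
On a fixed ball, the last error is $O(\lambda)$ with all derivatives. Together with \eqref{eq:tail}, this proves \eqref{eq:compare}.

In case (H), differentiating \eqref{eq:rescale} gives $\partial_sw=-\cM(w)+O(\lambda)$ in $C^k(B_R)$. In case (YM) the gauge depends on time, so $\partial_sw=V-d_w\xi$ for some $\xi$ with $\xi(0)=0$. The condition $y\hook\partial_sw=0$ forces $\xi(y)=\int_0^1y\hook V(ty)\,dt$. In both cases,
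\[
\|\partial_sw\|_{C^k(B_R)}\le C\|\cM(w)\|_{C^{k+1}(B_R)}+C\lambda .
\]
All derivatives of $\cM(w)$ are bounded on $B_{R+1}$. Interpolating between these bounds and \eqref{eq:compare} gives \eqref{eq:speed}.
\end{proof}

\section{A {\L}ojasiewicz inequality at conical shrinkers}\label{sec:loj}

Fix constants $C_k$, $k\ge0$. We say that a field has \emph{conical bounds} if it is smooth, is $N$-valued or in radial gauge, and satisfies
\begin{equation}\label{eq:C}
|\nabla^kT_w|\le C_k\jy^{-m-k}\qquad\text{for all }k\ge0. \tag{C}
\end{equation}
Throughout this section, $U$ is a shrinker with conical bounds on $\bR^n$.

\subsection{Weighted spaces}

For $p\in\{0,1\}$ and vector-valued functions, let $\cL_p=-\Delta+\frac12\,y\cdot\partial+\frac p2$ and
\[
\|a\|_*=\sup\big(\jy^p|a|+\jy^{p+1}|\partial a|\big),\qquad
\|f\|_{Y_p}=\big\|\jy^{p+3/2}f\big\|_{L^\infty}.
\]
Let $X_p$ be the Banach space of $C^1$ functions with finite norm $\|a\|_*+\|\cL_pa\|_{Y_p}$, where $\cL_pa$ is taken in distributions. It embeds in the Gaussian Sobolev space $\cH=H^1(\gamma)$. Recall that $\cH\subset L^2(\gamma)\subset\cH'$ with compact inclusions, and that $C_c^\infty$ is dense in all three spaces.

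\begin{lemma}\label{lem:rays}
Let $w$ have conical bounds on $B_r$, and suppose $|\cM(w)|+|\nabla\cM(w)|\le\jy^{-4}$ there. For $1\le R\le|y|<r$ and $y'=Ry/|y|$,
\[
\big||y|^pw(y)-R^pw(y')\big|\le CR^{-2},\qquad
\big||y|^{p+1}\partial w(y)-R^{p+1}\partial w(y')\big|\le C'R^{-2}.
\]
Here $C$ depends only on the constants in \eqref{eq:C}, and $C'$ depends also on $\sup\jy^p|w|$. In particular $\|U\|_*<\infty$, and $r^pU(r\,\cdot)$ converges locally uniformly on $\bR^n\setminus\{0\}$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Put $Z=y\hook T_w=2\Div T_w+2\cM(w)$. Then $|Z|\le C\jy^{-p-2}$ and $|\nabla Z|\le C\jy^{-p-3}$. In case (YM) we have $\partial Z=\nabla Z+w*Z$, so in both cases $|\partial Z|\le C'\jy^{-p-3}$. By \eqref{eq:radial},
\[
\frac d{dt}\big(t^pw(ty')\big)=t^{p-1}Z(ty'),\qquad
\frac d{dt}\big(t^{p+1}\partial w(ty')\big)=t^{p}\,\partial Z(ty').
\]
Integrate from $t=1$ to $t=|y|/R$.
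\end{proof}

\begin{lemma}\label{lem:fredholm}
Let $J=\cL_p+b_1\cdot\partial+b_0$, where $|b_1|\le C\jy^{-1}$ and $|b_0|\le C\jy^{-2}$. Then $J$ is Fredholm of index zero, both from $X_p$ to $Y_p$ and from $\cH$ to $\cH'$.
\end{lemma}

\begin{proof}
On $\cH$, the operator $J$ is a compact perturbation of the isomorphism $\cL_0+1$.

For $f\in Y_p$, Mehler's formula expresses $e^{-t\cL_0}f$, with $\zeta=e^{-t/2}$, as
\[
f_\zeta(y)=\int f\big(\zeta y+\sqrt{1-\zeta^2}\,z\big)\,d\gamma(z).
\]
Normalise $\|f\|_{Y_p}=1$. Using $\langle y+z\rangle^{-1}\le2\langle z\rangle\jy^{-1}$, and differentiating the Gaussian kernel for the second estimate, we find
\[
|f_\zeta(y)|\le C\langle\zeta y\rangle^{-p-3/2},\qquad
|\partial f_\zeta(y)|\le \frac{C\zeta}{\sqrt{1-\zeta^2}}\langle\zeta y\rangle^{-p-3/2}.
\]
If $p=0$, assume also that $\int f\,d\gamma=0$. Then $f_\zeta$ has mean zero, so $|f_\zeta(y)|\le C\zeta\jy$ for $\zeta\le\frac12$. The function
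\[
a=2\int_0^1\zeta^{p-1}f_\zeta\,d\zeta
\]
solves $\cL_pa=f$. Splitting the integral at $\zeta=1/(2\jy)$ gives $\|a\|_*\le C$. Integration by parts shows that $\cL_1$ is injective on $X_1$, and that the kernel of $\cL_0$ consists of constants while its range has mean zero. Thus $\cL_p:X_p\to Y_p$ has index zero.

A bounded sequence in $X_p$ is locally bounded in $W^{2,q}$ for every $q<\infty$, so it subconverges in $C^1_{\rm loc}$. Its image under $b_1\cdot\partial+b_0$ is uniformly $O(\jy^{-p-2})$, and therefore subconverges in $Y_p$. Hence $J-\cL_p$ is compact.
\end{proof}

\subsection{The gauge-fixed operator}

In case (H), put $\cN(a)=\cM(U+a)$. In case (YM), let $\delta_B=d_B^*+\frac12\,y\hook{}$ be the $L^2(\gamma)$-adjoint of $d_B$, so that $\cM(B)=\delta_BF_B$. In the spirit of the DeTurck trick, put
\[
\cN(a)=\cM(B)+d_B\delta_Ua,\qquad B=U+a .
\]
It matters that the outer derivative is $d_B$. Since $y\hook U=0$, the terms of $\cN(a)$ containing $y$ add up to
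\[
\tfrac12\big(y\hook F_B+d_B(y\hook B)\big)=\tfrac12(y\cdot\partial+1)B,
\]
by Cartan's formula, and this is linear in $B$. As $\cN(0)=0$, in both cases
\begin{equation}\label{eq:N}
\cN(a)=\cL_pa+Q(a),
\end{equation}
where, respectively,
\begin{align*}
Q(a)&=\Gamma(U)(\partial U,\partial U)-\Gamma(U+a)(\partial U+\partial a,\partial U+\partial a),\\
Q(a)&=U*\partial a+\partial U*a+a*\partial a+U*U*a+U*a*a+a*a*a .
\end{align*}
Since $\|U\|_*<\infty$, every term is $O(\jy^{-p-2})$ for small $a\in X_p$. The functions $h$ and $\Gamma$ extend holomorphically to a complex neighbourhood of the compact set $N$. Consequently $\cN:X_p\to Y_p$ and $a\mapsto\cF(U+a)$ are analytic near $0\in X_p$. Lemma \ref{lem:fredholm} applies to $J=D\cN(0)$.

\begin{lemma}\label{lem:MN}
If $a\in X_p$ is small and smooth, then $\|\cM(U+a)\|\le2\|\cN(a)\|$.
\end{lemma}

\begin{proof}
Only case (YM) needs an argument. The function $\xi=\delta_Ua$ is bounded. Since $\delta_B\delta_BF_B=0$, we have $\delta_Bd_B\xi=\delta_B\cN(a)$. Pair this with $\chi^2\xi$, where the cut-off $\chi$ increases to $1$ and $\|d\chi\|\to0$. We obtain $\|d_B\xi\|\le\|\cN(a)\|$, and $\cM(B)=\cN(a)-d_B\xi$.
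\end{proof}

Write $\|a\|_\flat=\|a\|_{C^1(\bR^n)}$ in case (H), and $\|a\|_\flat=\|a\|_{C^0(\bR^n)}$ in case (YM). The next proof follows Simon's reduction \cite{Sim83}. The field $a$ is not required to belong to $X_p$.

\begin{proposition}\label{prop:global}
There are $\eta_0>0$ and $\mu_0\in(1,2)$ such that
\[
|\cF(U+a)-\cF(U)|\le C\|\cN(a)\|^{\mu_0}
\]
for every smooth $a\in\cH$ with $\|a\|_\flat\le\eta_0$ and $\|\cN(a)\|\le1$.
\end{proposition}

\begin{proof}
Since $J:\cH\to\cH'$ has index zero, there is a finite-rank operator $\Pi$ such that $J+\Pi$ is invertible. By density we may take
\[
\Pi a=\sum_i\langle a,\phi_i\rangle_{L^2(\gamma)}\,\phi_i',\qquad \phi_i,\phi_i'\in C_c^\infty .
\]
Then $J+\Pi:X_p\to Y_p$ is injective and has index zero, so it too is invertible. Let $\Psi$ be the analytic local inverse of $\cN+\Pi:X_p\to Y_p$. On the finite-dimensional range of $\Pi$, the function $f(\xi)=\cF(U+\Psi(\xi))$ is analytic near $0$. The {\L}ojasiewicz inequality \cite{Loj65} provides $\mu_0\in(1,2)$ with
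\begin{equation}\label{eq:finite}
|f(\xi)-f(0)|\le C|\nabla f(\xi)|^{\mu_0}\qquad\text{for small }\xi .
\end{equation}

Given $a$, put $\xi=\Pi a$, $a'=\Psi(\xi)$ and $z=a-a'$. Then $\|a'\|_{X_p}\le C\eta_0$ and $\cN(a')=\Pi z$. In particular $a'$ is smooth, by elliptic regularity. From \eqref{eq:N},
\[
(J+\Pi)z=\cN(a)-\big[Q(a)-Q(a')-DQ(0)z\big].
\]
The bracket is bounded pointwise by $C\eta_0(|z|+|\partial z|)$. In case (YM) this needs no bound on $\partial a$, because
\[
a*\partial a-a'*\partial a'=a*\partial z+z*\partial a'.
\]
For small $\eta_0$ we can absorb the bracket, which gives $\|z\|_\cH\le C\|\cN(a)\|$. By Lemma \ref{lem:MN},
\[
\|\cM(U+a')\|\le2\|\Pi z\|\le C\|\cN(a)\|.
\]
The chain rule therefore gives $|\nabla f(\xi)|\le C\|\cN(a)\|$.

Finally, expand the energy density about $U+a'$. The remainder after the linear term is $O(|z|^2+|\partial z|^2)$, since $T_{U+a'}$ and $\|z\|_\flat$ are bounded. Hence
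\[
|\cF(U+a)-f(\xi)|\le C\|\cM(U+a')\|\,\|z\|+C\|z\|_\cH^2\le C\|\cN(a)\|^2 .
\]
Combining this with \eqref{eq:finite} proves the claim.
\end{proof}

\subsection{A Gaussian Coulomb gauge}

\begin{lemma}\label{lem:gauge}
In case \textup{(YM)}, let $b$ be a smooth compactly supported $1$-form with
\[
y\hook b=0,\qquad \jy|b|+\jy^2|d^*b|\le\eta .
\]
If $\eta$ is small, then $U+b$ is gauge equivalent to $U+a$, where $a\in\cH$ is smooth, $\delta_Ua=0$ and $\|a\|_\flat\le C\eta$. The constants do not depend on the support of $b$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of continuous $1$-forms with $y\hook b=0$ and with $\jy|b|+\jy^2|d^*b|$ bounded. For a $\mathfrak g$-valued $\phi\in X_0$ and $b\in\mathcal B$, put
\[
a(\phi,b)=E(\phi)\,d\phi+\mathrm{Ad}_{e^{-\phi}}(U+b)-U,\qquad
E(\phi)=\frac{1-e^{-\mathrm{ad}\,\phi}}{\mathrm{ad}\,\phi}.
\]
Thus $U+a$ is the transform of $U+b$ by $e^\phi$. Only the first term of $a$ has a radial component, so
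\[
\delta_Ua(\phi,b)=E(\phi)\cL_0\phi+O(\jy^{-2}).
\]
The remainder is linear in $d^*U,d^*b$ and quadratic in $\partial\phi,U,b$, with coefficients analytic in $\phi$. Hence $(\phi,b)\mapsto\delta_Ua(\phi,b)$ is a smooth map $X_0\times\mathcal B\to Y_0$.

Its $\phi$-derivative at the origin is $\delta_Ud_U$, which has index zero by Lemma \ref{lem:fredholm}. The kernel $\mathcal P$ of this operator consists of $U$-parallel sections. Integration by parts shows that the nonlinear map takes values in $Y_0\cap\mathcal P^\perp$, a subspace of codimension $\dim\mathcal P$. So $\delta_Ud_U$ maps onto that subspace. The implicit function theorem gives $\phi$ with $\|\phi\|_{X_0}\le C\eta$ and $\delta_Ua(\phi,b)=0$.

Clearly $|a|\le C\eta$, and $\phi$ is smooth by elliptic regularity. Since $\phi$ and $\Delta\phi$ are bounded, $\partial^2\phi$ is uniformly bounded in $L^2$ of unit balls. Hence $a\in\cH$.
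\end{proof}

\subsection{Localisation}

The following inequality requires closeness to $U$ only on one fixed ball.

\begin{theorem}\label{thm:local}
There are $R,\eta,C>0$ and $\mu\in(1,2)$ with the following property. If $L\ge2R$, and $w$ has conical bounds on $B_L$ and satisfies $\|w-U\|_{C^1(B_R)}\le\eta$, then
\[
\Big|\int_{B_L}\en_w\,d\gamma-\cF(U)\Big|\le CD^\mu,\qquad
D:=\|\cM(w)\|_{L^2(B_L,\gamma)}+e^{-L^2/8}.
\]
\end{theorem}

\begin{proof}
We will take $R$ large and $\eta=R^{-4}$. The left side is bounded, so we may assume that $D$ is as small as we wish, depending on $R$. Fix $\kappa>0$ such that $\mu:=(1-2\kappa)\mu_0>1$, and define $r$ by
\[
e^{-r^2/8}=D^{1-\kappa}.
\]
Then $r\le\sqrt{1-\kappa}\,L$, and $r\to\infty$ as $D\to0$. So we may assume $R+2\le r\le L-2$.

\emph{Step 1: $w$ is close to $U$ on $B_r$.} With respect to Lebesgue measure,
\[
\|\cM(w)\|_{L^2(B_{r+2})}\le CDe^{(r+2)^2/8}\le CD^{\kappa/2}.
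\]
By \eqref{eq:C}, $\cM(w)$ and its first two covariant derivatives are bounded. Interpolation on unit balls bounds $|\cM(w)|+|\nabla\cM(w)|$ on $B_r$ by a constant times a fixed positive power of $D$. For small $D$ this is at most $\langle r\rangle^{-4}$, so Lemma \ref{lem:rays} applies to $w$ as well as to $U$. Its first estimate bounds $\jy^p|w|$ on $B_r$ independently of $R$. The two estimates together give
\begin{equation}\label{eq:close}
\jy^p|w-U|+\jy^{p+1}|\partial(w-U)|\le C(R^{p+1}\eta+R^{-2})\le CR^{-2}\qquad\text{on }B_r,
\end{equation}
with $C$ independent of $R$.

\emph{Step 2: cutting off.} Let $\chi$ be a radial cut-off with uniformly bounded derivatives, supported in $B_r$ and equal to $1$ on $B_{r-1}$. Put $z=w-U$ and $b=\chi z$. On $B_r\setminus B_{r-1}$ we have $|T_{U+b}|\le C$ and $|\cM(U+b)|\le Cr$. In case (H) this follows from \eqref{eq:C}. In case (YM) it follows from \eqref{eq:C}, \eqref{eq:close} and
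\[
F_{U+b}=(1-\chi)F_U+\chi F_w+d\chi\wedge z+\tfrac12(\chi^2-\chi)[z\wedge z].
\]
Since $\cM(U+b)=0$ outside $B_r$,
\begin{align}
\|\cM(U+b)\|&\le CD+Cr^{n+1}e^{-(r-1)^2/8}\le CD^{1-2\kappa},\label{eq:cut1}\\
\Big|\cF(U+b)-\int_{B_L}\en_w\,d\gamma\Big|&\le Cr^ne^{-(r-1)^2/4}\le CD^{2-4\kappa}.\label{eq:cut2}
\end{align}

\emph{Step 3: applying the global inequality.} In case (H), put $a=b$. In case (YM), we have $y\hook z=0$ and $\chi$ is radial, so $d^*b=\chi\,d^*z$. By \eqref{eq:close}, Lemma \ref{lem:gauge} applies to $b$ when $R$ is large, and we let $a$ be the form it provides. In both cases $\|a\|_\flat\le CR^{-2}$ and
\[
\cF(U+a)=\cF(U+b),\qquad \|\cN(a)\|=\|\cM(U+b)\|.
\]
Fix $R$ so large that $\|a\|_\flat\le\eta_0$. Proposition \ref{prop:global}, \eqref{eq:cut1} and \eqref{eq:cut2} now give the result.
\end{proof}

\section{Structure of conical singularities}\label{sec:sing}

\subsection{Propagation of conical bounds}

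Let $U$ be a conical shrinker. We first show that, for as long as the rescaled flow stays close to $U$ on a fixed ball, it has conical bounds on an exponentially growing ball. With $\varepsilon$ and $K$ from Proposition \ref{prop:eps}, fix $R_0\ge2K+4$ such that $\en_U\le\varepsilon/2$ outside $B_{R_0/2}$.

\begin{lemma}\label{lem:propagate}
There are $\eta_1>0$ and constants $C_k$ such that the following holds for all large $s_*$. Suppose that $\|w(\cdot,s)-U\|_{C^1(B_{3R_0})}\le\eta_1$ for $s\in[s_*,s_1)$. Then, for $s\in[s_*+1,s_1)$, the field $w(\cdot,s)$ satisfies \eqref{eq:C} on $B_{L(s)}$, where
\[
L(s)=R_0\,e^{(s-s_*)/2}.
\]
On the corresponding region of $M$,
\begin{equation}\label{eq:physical}
|\nabla^kT|(x,t)\le C_k\big(|x|+\sqrt{-t}\,\big)^{-m-k}.
\end{equation}
\end{lemma}

\begin{proof}
For small $\eta_1$ and large $s_*$, the hypothesis implies that $\lambda^{2m}\en$ is bounded on $\{|y|<3R_0\}$ and is at most $\varepsilon$ on $\{R_0/2\le|y|<3R_0\}$, throughout $[s_*,s_1)$. Let $x=\lambda y$ and $t=-\lambda^2$. If $|y|\le2R_0$, then \eqref{eq:physical} follows from \eqref{eq:shi} at scale $\lambda/2$.

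If $2R_0\le|y|\le L(s)$, put $\rho=|x|/R_0$. The time $-\rho^2$ corresponds to
\[
s'=s-2\log(|y|/R_0)\in[s_*,s].
\]
At that time, $B_{K\rho}(x)$ lies in the annulus where $\rho^{2m}\en\le\varepsilon$. Proposition \ref{prop:eps} bounds $\rho^{2m}\en$ on $B_\rho(x)\times[-\rho^2/2,0)$. As $t\ge-\rho^2/4$, we may apply \eqref{eq:shi} at scale $\rho/2$, and \eqref{eq:physical} follows.

The $k$-th derivatives of the rescaled metric are $O(\lambda^k)$, and those of the rescaled background connection are $O(\lambda^{k+1})$. Since $\lambda\le C\jy^{-1}$ on $B_{L(s)}$, the estimates \eqref{eq:physical} imply \eqref{eq:C} after enlarging the constants.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $s_j\to\infty$ be a sequence along which the rescaled flow converges to $U$. Apply Lemma \ref{lem:propagate} with $s_*=s_j-\ell$ and $s=s_j$. Letting $j\to\infty$ and then $\ell\to\infty$, we see that $U$ satisfies \eqref{eq:C} on $\bR^n$. So Theorem \ref{thm:local} provides $R$, $\eta$ and $\mu$. We may assume $R\ge3R_0$ and $\eta\le\eta_1$.

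Now take $\ell$ large and then $j$ large, and set $s_*=s_j$ and $s_0=s_j+\ell$. We arrange that $L(s_0)\ge2R$ and
\[
\|w(\cdot,s)-U\|_{C^1(B_R)}\le\eta/4\qquad\text{for }s\in[s_*,s_0].
\]
Let $s_1\in(s_0,\infty]$ be maximal such that this norm is at most $\eta$ on $[s_*,s_1)$. By Lemma \ref{lem:propagate}, both Lemma \ref{lem:compare} and Theorem \ref{thm:local} apply on $[s_0,s_1)$ with $L=L(s)$. All constants below are independent of $\ell$ and $j$.

\emph{Decay of the weighted energy.} By \eqref{eq:monos}, we can choose $C'$ so that
\[
W(s)=\Theta(s)-\cF(U)+C'\lambda+L(s)^{-1}
\]
satisfies
\begin{equation}\label{eq:W}
-W'\ge\cD+\lambda+\tfrac12L^{-1}\qquad\text{for all }s\ge s_0 .
\end{equation}
Since $\Theta(s)\to\cF(U)$, the function $W$ decreases to zero, and in particular it is positive. On $[s_0,s_1)$, the quantity $D$ of Theorem \ref{thm:local} satisfies $D^2\le-CW'$, by \eqref{eq:compare} and \eqref{eq:W}. Therefore
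\[
W\le C(D^\mu+\lambda+L^{-1})\le C(-W')^{\mu/2}.
\]
Put $\alpha=\mu/(2-\mu)>1$. The last inequality says that $(W^{-1/\alpha})'\ge c$, whence
\[
W(s)\le C(\Lambda+s-s_0)^{-\alpha}\quad\text{on }[s_0,s_1),\qquad \Lambda:=W(s_0)^{-1/\alpha}.
\]
Note that $\Lambda\to\infty$ as $\ell,j\to\infty$.

\emph{Finite length.} Choose $\beta\in(0,1)$ such that $\nu:=\beta(1+\alpha)/2-1>0$. On the part of $[s_0,s_1)$ where $\Lambda+s-s_0\in[q,2q]$, H\"older's inequality gives
\[
\int(-W')^{\beta/2}\,ds\le q^{1-\beta/2}(Cq^{-\alpha})^{\beta/2}=Cq^{-\nu}.
\]
Sum over dyadic values of $q$, and use \eqref{eq:speed} and \eqref{eq:W}. For all $k$, all $s\in[s_0,s_1)$ and all $R'\le L(s)-1$, we obtain
\begin{equation}\label{eq:length}
\int_s^{s_1}\|\partial_sw\|_{C^k(B_{R'})}\le C_{k,R'}\,(\Lambda+s-s_0)^{-\nu}.
\end{equation}
Fix $\ell$ and $j$ so large that $C_{1,R}\Lambda^{-\nu}\le\eta/4$. Then $\|w-U\|_{C^1(B_R)}\le\eta/2$ on $[s_*,s_1)$, and maximality forces $s_1=\infty$. By \eqref{eq:length}, $w(\cdot,s)$ converges in every $C^k(B_{R'})$ at rate $s^{-\nu}$. The limit is $U$, because a subsequence converges to $U$. This proves (i).

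\emph{The terminal time.} The radius $\lambda L(s)=R_0e^{-s_*/2}$ does not depend on $s$, so \eqref{eq:physical} proves (ii). The velocity $v=\Div T$ and all its derivatives are then bounded up to $t=0$ on compact subsets of a punctured neighbourhood of $x_0$. Hence the flow extends smoothly there.

Let $x\in\bR^n\setminus\{0\}$ and $r>1$, and let $\rho$ be small. By (ii), between the times $-\rho^2/r^2$ and $0$, the $\rho$-dilate of the solution changes at $x$ by at most
\[
C\rho^p\,(\rho^2/r^2)\,|\rho x|^{-m-1}=Cr^{-2}|x|^{-m-1}.
\]
In case (YM), we write both connections in the radial gauge of the earlier one. At the earlier time, the dilate equals $r^pw(rx,s)$ with $e^{-s/2}=\rho/r$. By (i) this tends to $r^pU(rx)$ as $\rho\to0$. By Lemma \ref{lem:rays}, $r^pU(rx)\to U_\infty(x)$ as $r\to\infty$. Letting $r=r(\rho)\to\infty$ slowly enough proves (iii). \qed

\subsection{Type-I singularities and proof of Theorem \ref{thm:B}}

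Suppose that the flow is of Type I at $x_0$. By \eqref{eq:shi}, Lemma \ref{lem:compare} applies on every fixed ball for large $s$, and $w(\cdot,s)$ is bounded in $C^\infty_{\rm loc}$. Since $\int^\infty\cD\,ds<\infty$, the estimates \eqref{eq:compare} and \eqref{eq:speed} show that every sequence $s_j\to\infty$ has a subsequence producing a tangent flow $U$. Moreover, every $\nabla^kT_U$ is bounded on $\bR^n$. This is the subsequential convergence of \cite{GH96,Wei04,DLS21}. It remains to show that $U$ is conical, which we do by dimension reduction, cf.\ \cite{LW99}.

\begin{proposition}\label{prop:conical}
If $n=2m+1$, every shrinker with bounded $T_U$ is conical.
\end{proposition}

\begin{proof}
Suppose that $|T_U(y_i)|\ge c>0$, where $|y_i|\to\infty$ and $y_i/|y_i|\to x_1$. By \eqref{eq:radial},
\[
\bar u(x,t)=(-t)^{-p/2}\,U\big(x/\sqrt{-t}\,\big)
\]
is a Type-I solution on $\bR^n$. Let $U'$ be a tangent flow of $\bar u$ at $x_1$. We have
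\[
|T_{\bar u}|\big(y_i/|y_i|,-|y_i|^{-2}\big)\ge c|y_i|^m\to\infty,
\]
so $T_{\bar u}$ is unbounded near $(x_1,0)$. By Proposition \ref{prop:eps}, $T_{U'}\not\equiv0$.

The shrinker equation and \eqref{eq:shi} give
\[
|x\hook T_{\bar u}|=2(-t)|\Div T_{\bar u}|\le C(-t)^{(1-m)/2}.
\]
After rescaling by $\lambda$ about $(x_1,0)$, this reads $|(x_1+\lambda y)\hook T_w|\le C\lambda$. Hence $x_1\hook T_{U'}=0$.

For the shrinker $U'$ we have $j_k=\frac12y_iS_{ik}$. The second identity in \eqref{eq:cons} has no error term on $\bR^n$, and becomes
\[
\Div\big(e^{-|y|^2/4}S\big)=e^{-|y|^2/4}\,\nabla\en .
\]
Pair it with $Y=y-\langle y,x_1\rangle x_1$ and integrate by parts. Since $S(x_1,x_1)=0$, we have $\langle S,\nabla Y\rangle=2m\,\en$, and so
\[
2m\int\en_{U'}\,d\gamma=\int\en_{U'}\Big(n-1-\tfrac12|Y|^2\Big)d\gamma .
\]
As $n-1=2m$, this forces $\en_{U'}\equiv0$, a contradiction.
\end{proof}

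\begin{proof}[Proof of Theorem \ref{thm:B}]
A tangent flow at $x_0$ exists, and it is conical by Proposition \ref{prop:conical}. So Theorem \ref{thm:A} applies. If the flow is of Type I everywhere, then each point of $M$ has a punctured neighbourhood of regular points. When $M$ is compact, the singular set is therefore finite.
\end{proof}

\begin{remark}
The dimension enters only in the last line of the proof of Proposition \ref{prop:conical}. In case (H), Theorem \ref{thm:B} therefore holds in any dimension $n$ for which every shrinker $\bR^{n-1}\to N$ with bounded gradient is constant.
\end{remark}

\begin{remark}
For a shrinker with a cylindrical end, the coefficients of the linearised operator do not decay, and Jacobi fields can be unbounded. Lemma \ref{lem:fredholm} and the analytic reduction then no longer apply, and our argument leaves uniqueness open in that case.
\end{remark}

\end{document}
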